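\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\val}{\operatorname{val}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\fM}{\mathfrak M}
\newcommand{\lh}[1]{\overleftarrow{#1}}
\newcommand{\rh}[1]{\overrightarrow{#1}}

\title{Growth functions of finitely presented semigroups and algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a function such that $f(n)/n^{2+\varepsilon}$ is nondecreasing for some $\varepsilon>0$. We prove that $f$ is equivalent to the growth function of a finitely presented semigroup, or of a finitely presented associative algebra, if and only if it is equivalent to a nondecreasing submultiplicative function computable from above.

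We also find all Gelfand--Kirillov dimensions of finitely presented semigroups and algebras. The value $2.5$ is among them, which answers a question of I.~A.~Ivanov-Pogodaev and A.~Ya.~Kanel-Belov.

The proof has two parts. The first is a Higman embedding theorem with control of growth: a recursively presented semigroup or algebra of growth $\gamma(n)$ embeds in a finitely presented one of growth $n^2\gamma(n)$. The second is a sequence of finitely presented semigroups, each containing a stretched copy of the next.
\end{abstract}

\maketitle

Keywords: finitely presented semigroups, finitely presented algebras, growth functions, Gelfand--Kirillov dimension, Higman embedding.

UDC: 512.53. MSC: 20M05, 16P90.

\tableofcontents

\section{Introduction}

This paper is about the question of which functions are growth functions of finitely presented semigroups and algebras. We write $f\sim g$, and call $f$ and $g$ {\it equivalent}, if $f(n)\le Cg(Cn)$ and $g(n)\le Cf(Cn)$ for some integer $C$ and all $n$. A function $g$ is {\it submultiplicative} if $g(m+n)\le g(m)g(n)$. It is {\it computable from above} if the pairs $(n,r)$ with $r$ rational and $g(n)<r$ form a recursively enumerable set. Our main result is the following.

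\medskip
{\bf Theorem A.} {\it Let $F$ be a field, and let $f\colon\mathbb N\to[1,\infty)$ be such that $f(n)/n^{2+\varepsilon}$ is nondecreasing for some $\varepsilon>0$. The following conditions are equivalent:

{\rm 1)} $f$ is equivalent to the growth function of a finitely presented semigroup;

{\rm 2)} $f$ is equivalent to the growth function of a finitely presented associative $F$-algebra;

{\rm 3)} $f$ is equivalent to the growth function of a finitely generated recursively presented semigroup;

{\rm 4)} $f$ is equivalent to a nondecreasing submultiplicative function $g\colon\mathbb N\to[1,\infty)$ that is computable from above.}
\medskip

For example, the growth types of finitely presented semigroups include $n^\alpha$ for every computable $\alpha>2$, $n^3\log n$, $n^{\log n}$, $\exp(n^\alpha)$ for every computable $\alpha\in(0,1)$, and $\exp(n/\log n)$. All of them also occur for finitely presented Lie algebras (Corollary~\ref{lie}).

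Ivanov-Pogodaev and Kanel-Belov \cite{IK} asked whether a finitely presented semigroup can have Gelfand--Kirillov dimension $2.5$. Theorem~A gives a positive answer. In fact we can list all possible values.

\medskip
{\bf Theorem B.} {\it The Gelfand--Kirillov dimensions of finitely presented semigroups are exactly $0$, $1$, $\infty$, and those real numbers $\alpha\ge2$ that are upper limits of sequences of rationals computable with an oracle for the halting problem. The same holds for finitely presented associative algebras over any field.}
\medskip

One step of the proof is an embedding theorem that needs no assumption on the growth.

\medskip
{\bf Theorem C.} {\it A finitely generated recursively presented semigroup (nonzero associative algebra) with growth function $\gamma$ embeds in a finitely presented semigroup (associative algebra) whose growth function is equivalent to $n^2\gamma(n)$.}
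\medskip

Thus the embedding preserves subexponential growth, and it raises the Gelfand--Kirillov dimension by $2$. For instance, the first Grigorchuk group lies in a finitely presented semigroup of intermediate growth.

Section~\ref{earlier} reviews earlier work. Theorem~C is proved in Section~\ref{embedding}, and Theorems~A and~B in Sections~\ref{stretching} and~\ref{hierarchy}.

\section{Content of earlier works}\label{earlier}

{\bf Finitely generated objects.} The Gelfand--Kirillov dimension of a semigroup or algebra with growth function $\gamma$ is $\limsup\log\gamma(n)/\log n$. By Bergman's gap theorem it belongs to $\{0,1\}\cup[2,\infty]$, and all these values occur; see \cite{KL}. Smoktunowicz and Bartholdi \cite{SB} realized every increasing submultiplicative function up to a polynomial factor. Bell and Zelmanov \cite{BZ} described all growth functions of finitely generated semigroups and algebras up to equivalence. Greenfeld, Leemann, Moreira and Zelmanov \cite{GLMZ} realized the functions $n^2h(n)$, with $h$ nondecreasing and submultiplicative, by simple algebras and by semigroups with the identity $x^3=0$. These results allow infinitely many defining relations.

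\medskip
{\bf Finitely presented objects.} Here the earlier results give particular examples. Belov and Ivanov \cite{BI} constructed a finitely presented semigroup of non-integer dimension; the value quoted in \cite{IK} is $10.5$. Ko\c cak \cite{Ko} obtained finitely presented algebras of growth $\exp(n^{d/(d+1)})$ for all positive integers $d$, the case $d=1$ being known before.

\medskip
{\bf Embeddings.} Higman's embedding theorem \cite{Hi} was carried over to semigroups by Murskii \cite{Mu} and to associative algebras by Belyaev \cite{Be}. These theorems do not bound the growth. The loss of $2$ in the dimension in Theorem~C is the same as in the embeddings of countably generated algebras in finitely generated ones \cite{BSS,AAJZ}.

\medskip
{\bf Methods.} Writing counter machines as semigroup relations is classical; see \cite{Mi,KS}. The idea of replacing linear relations by equalities of words is Belyaev's. From \cite{IK} we take the plan of forcing a hierarchical structure on nonzero words by finitely many local relations, and of reducing an arbitrary word either to zero or to a canonical form. Our hierarchy comes from a machine that uses its own description. This device is due to G\'acs \cite{Ga} for cellular automata and to Durand, Romashchenko and Shen \cite{DRS} for tilings. The additional difficulty here is that every subword of an unfinished computation is an element of the semigroup, and all these elements have to be counted up to a constant factor.

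\medskip
Besides Bergman's theorem and the basic facts of computability theory, the proofs of Theorems A--C use two results. The logarithm of the product of the primes up to $x\ge2$ lies between two positive multiples of $x$ (Chebyshev). Primality can be decided in polynomial time \cite{AKS}.

\section{Cells and their values}\label{cells}

Our semigroups have a zero, and relations have the form $u=v$ or $u=0$, with $u,v$ nonempty words. A finite presentation of this kind becomes an ordinary one when $0$ is added to the generators. For real $n$, let $\gamma_S(n)$ be the number of nonzero elements of $S$ represented by nonempty words of length at most $n$. For an algebra we take the dimension of the span of these words. Logarithms are to base $2$. The letter $C$ denotes constants that may change from one formula to the next.

Lower bounds on growth will come from the following observation.

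\begin{lemma}[On values]\label{values}
Let $S$ be given by a presentation. Let $\cW$ be a set of words and $\val$ a map from $\cW$ to a semigroup with zero. Suppose that:

{\rm 1)} applying a defining relation $u=v$ in either direction to a word of $\cW$ gives a word of $\cW$ with the same value;

{\rm 2)} a word of $\cW$ that contains the left side of a defining relation $u=0$ has value $0$.

\noindent Give the value $0$ to all words outside $\cW$. Then words equal in $S$ have the same value, and words equal to zero have value $0$.
\end{lemma}

\begin{proof}
By 1), both $\cW$ and its complement are preserved by the relations $u=v$. So no step of a derivation changes the value.
\end{proof}

The following arrangement will be used three times. The alphabet is divided into {\it ground} and {\it auxiliary} letters, and certain words in the auxiliary letters are called {\it cells}. A {\it closed word} is a nonempty product of ground letters and cells. The {\it form relations} are the relations $yy'=0$ for all two-letter words that do not occur in closed words.

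Each time the family of cells will visibly have two properties. First, a letter that begins (ends) some cell occurs in cells only in the first (last) place. Second, a word is a cell as soon as its first letter begins some cell, its last letter ends some cell, and each of its two-letter subwords occurs in some cell. It follows that a closed word factors uniquely into ground letters and cells. It also follows that a word to which no form relation applies is of one of two kinds:

1) an {\it inner piece}, that is, a subword of a cell that contains neither its first nor its last letter;

2) a word $lwl'$, where $l$ is a proper suffix of a cell, $w$ is closed, $l'$ is a proper prefix of a cell, and any of the three may be empty.

Values will be assigned to cells. A ground letter is its own value, and the value of a closed word is the product of the values of its factors.

\begin{definition}
A {\it printer} is a deterministic machine with two output channels, on each of which it writes a word from right to left. It is started in its initial state with {\it arbitrary} contents of its memory. If it halts, its {\it output} is the pair of words written.
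\end{definition}

\section{Embedding in a finitely presented semigroup}\label{embedding}

A {\it counter printer} has finitely many counters. An instruction increases a counter, or tests a counter for zero and decreases it if it is positive, or prints a letter on one of the channels. There is one halting state, distinct from the initial state. Counter machines compute all partial recursive functions \cite{Mi}. Hence every recursively enumerable set of pairs of words is the set of all outputs of some counter printer: it clears all counters but the first, and takes the first as an index in the enumeration.

Let $T$ be a semigroup with zero and with identity $e\ne0$, generated by a finite set $X\ni e$. Suppose that $T$ is defined by a finite set of relations $\cR_0$, including $ex=xe=x$ for $x\in X$, and by the equalities $u=v$ for $(u,v)\in\cR$. Here $\cR$ consists of pairs of nonempty words and is the set of outputs of a counter printer with $m$ counters and $\nu$ states. A relation $u=0$ can be put in $\cR$ as $u=o$, where $o$ is a letter and $o=0$ belongs to $\cR_0$.

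We store the memory in one positive integer, the {\it register}. Let $\pi_1<\dots<\pi_m$ be the first $m$ primes, let $\pi$ be the least prime greater than $2\pi_m$, and put $d=\pi\pi_1\cdots\pi_m$. The counters are the exponents of $\pi_1,\dots,\pi_m$ in the register. The exponent of $\pi$ is the remaining time. A step {\it fails} if the register is not divisible by $\pi$. Otherwise it carries out the current instruction and divides by $\pi$. So a successful step multiplies the register by a number $\theta<1/2$ of the form $1/\pi$, $\pi_i/\pi$ or $1/(\pi\pi_i)$.

Let $q$ denote a pair consisting of a non-halting state and a channel. Suppose that the register equals $dj+r+1$, where $0\le r<d$. The step succeeds if and only if $\pi\mid r+1$. In that case the new register is $\xi j+\eta+1$, where $\xi=\theta d$ and $\eta=\theta(r+1)-1$ are integers between $0$ and $d/2$. Let $q'$ be the new state paired with the same channel. Let $x$ be the letter printed on this channel at this step, or the empty word if there is none. Then $\xi,\eta,q',x$ depend only on $q$ and $r$.

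The ground letters are those of $X$. The auxiliary letters are $A,B,a,b$ and the {\it heads} $\lh q$, $\rh q_r$ (for $\pi\mid r+1$) and $z$. The cells are the words
$$Aa^iYb^jB,\qquad Y\text{ a head},\quad i,j\ge0,\quad j=0\text{ if }Y=z.$$
We also add $2\nu$ {\it flags} $\varphi_1,\dots,\varphi_\nu,\psi_1,\dots,\psi_\nu$, which take no part in the form relations. The semigroup $S$ has the following relations.

\medskip
{\bf Category 1}: the form relations, the relations $\cR_0$, and
$$y\varphi_i=\psi_iy=0\ \text{ for all letters }y,\qquad \varphi_iy=0\ \text{ for }y\ne b,\qquad y\psi_i=0\ \text{ for }y\ne a.$$

{\bf Category 2} ({\it moves}; they are equalities, and the arrow marks the direction of reduction):
\begin{gather*}
a^d\lh q\to\lh q\,b,\qquad
Aa^r\lh q\to\begin{cases}Aa^\eta\rh q_r&\text{if }\pi\mid r+1,\\ 0&\text{otherwise}\end{cases}\qquad(0\le r<d),\\
\rh q_r\,b\to a^\xi\rh q_r,\qquad \rh q_rB\to\lh{q'}Bx,\qquad az\to z,\qquad AzB\to e.
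\end{gather*}
If the new state is the halting one, $\lh{q'}$ stands for $z$.

\medskip
{\bf Category 3} (the {\it switch}): $\lh{q_1}B=\lh{q_2}B$, where $q_1,q_2$ are the initial state paired with the two channels.

\begin{lemma}[On counter cells]\label{counter}
The identity map of $X$ extends to an embedding $T\to S$. For all integers $n\ge1$,
$$\nu^2n^2\gamma_T(n)\le\gamma_S(7n),\qquad \gamma_S(n)\le C\nu^2n^2\gamma_T(Cn),$$
where $C$ depends only on the number of counters.
\end{lemma}

\begin{proof}
Exactly one move applies to each cell. Starting from $Aa^i\lh qB$, the head travels to $A$ and back, and so performs one step on the register $i+1$. An arbitrary cell of length $n$ becomes zero, or takes the form $Aa^i\lh qB$ or $Aa^izB$ with $i<dn$, after emitting at most one letter. Each further step at least halves the register. So the moves turn the cell into zero or into a word over $X$ of length at most $2+\log(dn)$. We take the corresponding element of $T$ as the value of the cell.

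Let us check Lemma~\ref{values} for the set of closed words. Inspection of the rules shows that each relation $u=v$, applied in either direction, takes closed words to closed words. Moves and the relations $\cR_0$ preserve values by definition. The switch exchanges two cells $Aa^i\lh{q_1}B$ and $Aa^i\lh{q_2}B$. They carry out the same run of the printer from its initial state, and differ only in the channel that is emitted. Either both fail, or they reduce to $eu$ and $ev$ with $(u,v)\in\cR$. In both cases their values agree. A closed word containing the left side of a zero relation contains a failing cell or a zero of $T$, so its value is $0$.

Conversely, let $(u,v)\in\cR$. Choose a register that holds suitable counters and enough time. Then the switch and the moves give $eu=ev$ in $S$. So the homomorphism $T\to S$ is defined, and by Lemma~\ref{values} it is injective.

For the lower bound fix words $l=\varphi_sb^jB$ and $l'=Aa^i\psi_{s'}$ with $1\le i,j\le n$. Let $\cW$ consist of the words $lwl'$ with $w$ closed, and put $\val(lwl')=\val(w)$. Each side of a move or of the switch contains a head and extends beyond the cell of this head by at most one ground letter. So these relations, like those of $\cR_0$, act only inside $w$, and Lemma~\ref{values} applies. Different pairs $(l,l')$ give disjoint sets $\cW$. Hence the elements $ltl'$, where $t\in T\setminus\{0\}$, are nonzero and pairwise distinct. If $t$ has length at most $n$, then $ltl'$ has length at most $7n$. This gives the first inequality.

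For the upper bound take a nonzero word of length at most $n$. There are $O(\nu n^2)$ inner pieces, with or without a flag. Any other word is $lwl'$ as in Section~\ref{cells}, except that we also allow $l=\varphi_sb^jB$ and $l'=Aa^i\psi_s$. The closed part equals a word over $X$ of length $O(n)$.

If $l$ contains a head, the moves turn it into $zB$ or $a^r\lh q\,b^jB$, with $r<d$ and $j\le n$, followed by at most one letter of $X$. If $l'$ contains a head, they turn it into $Az$ or $Aa^i\rh q_r$ with $i=O(n)$. Together with the ends that have no head, this leaves $O(\nu n)$ possibilities on each side. The second inequality follows.
\end{proof}

We call a finitely generated $F$-algebra {\it recursively presented} if it is defined by a recursively enumerable set of integer polynomials in the generators and in finitely many fixed scalars. For a finitely generated field $F$ this is the usual notion, since denominators can be cleared. Embeddings of algebras are not required to preserve the identity.

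\begin{proof}[Proof of Theorem C]
For a semigroup, adjoin a zero and an identity and apply Lemma~\ref{counter}.

Let $\cA=F\langle x_1,\dots,x_t\rangle/I$ be a recursively presented algebra, with an identity adjoined if necessary. Put $T=M_3(\cA)$. This algebra contains $\cA$ and has equivalent growth. Let $X$ consist of the identity matrix $e$ and the matrices $e\pm yE_{ij}$, where $i\ne j$ and $y$ is $1$, a generator, or one of the fixed scalars. These matrices generate the finitely presented algebra $M_3(F\langle x_1,\dots,x_t\rangle)$. Let $\cR_0$ be a finite set of its defining relations, written as linear combinations of nonempty words over $X$.

For distinct $i,j,k$, the group commutator of $e+yE_{ij}$ and $e+y'E_{jk}$ is $e+yy'E_{ik}$. Also $(e+yE_{ij})(e+y'E_{ij})=e+(y+y')E_{ij}$. So for each defining polynomial $g$ of $\cA$ we can compute a word $w_g$ over $X$ that represents $e+gE_{13}$. Then $T$ is defined by $\cR_0$ and the recursively enumerable set of equalities $w_g=e$.

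Now let the relations of Categories 1--3 define an algebra. The reductions in the proof of Lemma~\ref{counter} give spanning sets, and hence the upper bound. Each map $\val$ in that proof extends to a linear map from the free algebra to $T$. Multiply a relation of $\cR_0$ by words on both sides. Then either all the resulting terms lie in $\cW$ or none do, and in both cases $\val$ sends their combination to zero. Thus $\val$ vanishes on the ideal of relations. So $T$ is embedded, and the subspaces $lTl'$ are copies of $T$ whose sum is direct. This gives the lower bound.
\end{proof}

\section{Stretching and reduction to canonical form}\label{stretching}

Theorem C alone gives no dimension strictly between $2$ and $3$, or between $3$ and $4$. We shall instead apply Lemma~\ref{counter} to infinitely many finite semigroups, whose letters will be represented by longer and longer words. In this section we construct one step of this process. It makes all letters of a semigroup long and keeps an almost exact count of the elements that appear.

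For an integer $k\ge2$ put
$$m=\lceil\log k\rceil^2,\qquad Q=Q_k=\prod_{p\le k^3,\ p\text{ prime}}p,\qquad D=D_k=2^{k^2}Q_k.$$
Thus $\log Q$ has order $k^3$. Let $S'$ be a finitely presented semigroup. Suppose that its letters $y$ have distinct {\it names} $\bar y$, which are nonempty words of length at most $m$ in two letters $c_0,c_1$. Words in $c_0,c_1$ will be called {\it binary}. We shall construct embeddings
$$S'\longrightarrow G\longrightarrow H\longrightarrow Z.$$
The first spells out the names. The second replaces the list of relations of $S'$ by a machine that prints them. The third makes the words long.

\subsection{Codes}

The semigroup $G$ has the letters $\#,c_0,c_1,J,\lambda,\rho$. Put $\sigma(y)=\#\bar yJ$ and extend $\sigma$ to words. The relations of $G$ are as follows.

\medskip
{\bf Category G1}: $\lambda^{D+1}=\rho^{D+1}=0$, and all two-letter words are zero except
$$\lambda\lambda,\quad\lambda\#,\quad\#c_i,\quad c_ic_j,\quad c_iJ,\quad J\#,\quad J\rho,\quad\rho\rho.$$

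{\bf Category G2}: $v=0$ for binary words $v$ of length $m+1$; $\#vJ=0$ for nonempty binary words $v$ of length at most $m$ that are not names; $\sigma(u)=\sigma(v)$ and $\sigma(u)=0$ for the defining relations $u=v$ and $u=0$ of $S'$, respectively.

\begin{lemma}[On codes]\label{codes}
{\rm 1.} The elements $\lambda^i\sigma(t)\rho^j$, where $1\le i,j\le D$ and $t\in S'\setminus\{0\}$, are nonzero and pairwise distinct.

{\rm 2.} A nonzero word of $G$ is $\lambda^i$, $\rho^i$, $v$, or $l\sigma(w)l'$. Here $w$ is a word of $S'$, possibly empty; $l$ is empty or of the form $\lambda^i$ or $vJ$; and $l'$ is empty or of the form $\rho^i$ or $\#v$. In each case $i\le D$ and $v$ is binary of length at most $m$.
\end{lemma}

\begin{proof}
1. Fix $i,j$, and give the word $\lambda^i\sigma(w)\rho^j$ the value $w\in S'$. An occurrence of $\sigma(u)$ in it begins with $\#$ and ends with $J$, so it comes from an occurrence of $u$ in $w$. The other relations do not apply. Now use Lemma~\ref{values}.

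2. Cut the word before each $\#$ and after each $J$.
\end{proof}

{\bf Remark.} The powers of $\lambda$ and $\rho$ provide exactly $D$ ends on each side of a word. All the other ends that appear below will be far fewer, so a rough count of them will be enough.

\subsection{Tape cells}

Write each relation $u=0$ of Category G2 as $u=\#\#$. Then Category G2 becomes a set $\cR_k(S')$ of pairs of nonempty words in $\#,c_0,c_1,J$. None of these words begins with $J$.

A {\it tape printer} is a one-tape Turing machine that prints the letters $\#,c_0,c_1,J$. Its squares are numbered $1,2,\dots$ from right to left. The tape has a read-only track, which carries the binary expansion of $k$, and a work track with arbitrary initial contents. The machine starts on square $1$. It prints and halts only there, and a printing step changes only the state. A halting instruction writes one last letter, different from $J$, on each channel.

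\begin{definition}
A tape printer {\it serves $S'$ at level $k$} if all its outputs belong to $\cR_k(S')$, and each pair in $\cR_k(S')$ is the output of some run of fewer than $k$ steps.
\end{definition}

Fix a tape printer $\fM$. In the rest of this section, implied constants depend only on $\fM$. The ground letters of $H$ are the letters of $G$. The auxiliary letters are:

1) $K_j$ for $k<j\le2k$;

2) {\it squares} $[j,a,\theta]$, where $1\le j\le k$, $a$ is a work symbol, and $\theta$ is $\triangleleft$ (if $j>1$), $\triangleright$ (if $j<k$), or a triple $(q,t,\kappa)$ consisting of a state, a time $0\le t\le k$ and a channel;

3) {\it erasers} $E_j^g$ for $1\le j\le2k$ and $g\in\{\#,c_0,c_1\}$.

A square carrying a triple is a {\it head}. A {\it working cell} is a word
$$K_{2k}\cdots K_{k+1}[k,a_k,\theta_k]\cdots[1,a_1,\theta_1]$$
with exactly one head, in which the squares to the left of the head carry $\triangleleft$ and those to the right carry $\triangleright$. The remaining cells are the words $y_{2k}\cdots y_{j+1}E_j^g$, where $y_i=K_i$ for $i>k$ and $y_i=[i,a_i,\triangleleft]$ for $i\le k$. The relations of $H$ are as follows.

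\medskip
{\bf Category H1}: the form relations, Category G1, $y\lambda=0$ for all letters $y\ne\lambda$, and $\rho y=0$ for all letters $y\ne\rho$.

\medskip
{\bf Category H2} (moves). A head is sent to $0$ if its time is $k$, or if its instruction would leave the squares $1,\dots,k$, or would print or halt away from square $1$. For all other heads the moves follow the instruction. An ordinary step rewrites the head, and its neighbour if the head moves, and increases the time by one. A printing step and a halting step are
$$[1,a,(q,t,\kappa)]\to[1,a,(q',t+1,\kappa)]\,y,\qquad [1,a,(q,t,\kappa)]\to E_1^g.$$
Here $y$ is the letter printed on channel $\kappa$ or the empty word, and $g$ is the last letter for channel $\kappa$. Erasers move by the rules
$$[j+1,a,\triangleleft]E_j^g\to E_{j+1}^g\ \ (j<k),\qquad K_{j+1}E_j^g\to E_{j+1}^g\ \ (k\le j<2k),\qquad E_{2k}^g\to g.$$

{\bf Category H3} (switches): $[1,a,(q_0,0,1)]=[1,a,(q_0,0,2)]$, where $q_0$ is the initial state.
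\medskip

The read-only symbol on square $j$ is determined by $j$ and $k$, so it need not be recorded in the letter. Note that the presentation of $H$ depends only on $\fM$ and $k$. We call $J$ and the letters $K_j$ {\it heavy}, and the other letters of $H$ {\it light}.

\begin{lemma}[On tape cells]\label{tape}
Suppose that $\fM$ serves $S'$ at level $k$. Then the identity map of the ground letters extends to an embedding $G\to H$. A closed word with $n$ heavy letters is zero or equals a word of $G$ with at most $n$ letters $J$. There are $2^{O(k)}$ subwords of cells.
\end{lemma}

\begin{proof}
Exactly one move applies to each cell. Since the time increases, the moves turn the cell into zero or into a nonempty word in $\#,c_0,c_1,J$. We take this element of $G$ as its value. A working cell has $k$ heavy letters and emits at most $k$ letters $J$. The other cells emit none. This proves the assertion about closed words. The last assertion holds because a cell is determined by at most $k$ work symbols and its head or eraser.

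We check Lemma~\ref{values} for closed words. Moves with nonzero right side and switches take closed words to closed words in both directions. Moves preserve values. Two cells exchanged by a switch carry out the same run of $\fM$ from its initial state. They both become zero, or they reduce to the two words of a pair in $\cR_k(S')$. So their values agree. The zero relations of Category H1 apply only to closed words of value $0$. For $y\lambda$ and $\rho y$ this holds because cells emit neither $\lambda$ nor $\rho$.

Finally, a run of fewer than $k$ steps stays within $k$ squares. So each relation of Category G2 follows from one switch and a sequence of moves. Hence $G\to H$ is a homomorphism, and it is injective by Lemma~\ref{values}.
\end{proof}

\subsection{Spacers}

Heavy letters occur in the presentation of $H$ only in two-letter zero relations, and in relations $\alpha J=\beta$ and $K_j\alpha=\beta$ with light letters $\alpha,\beta$. We now replace each heavy letter by a word $Ls^QR$. The relations have to count the letters $s$, and they do this by compressing them. To keep the word long, a run of $s$ will be compressed only in the presence of a spare run.

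We describe the construction for $J$. Each $K_j$ gets its own disjoint copy of the mirror construction, in which words are read backwards, $L$ is exchanged with $R$, and primed letters with unprimed ones.

The ground letters of $Z$ are the light letters of $H$. The auxiliary letters for $J$ are
$$L,\ R,\ M,\ s,\qquad P,\ x,\ B_{p,r},\qquad P',\ x',\ B'_{p,r},$$
where $p\le k^3$ is prime and $r\in\mathbb Z/p\mathbb Z$, and one letter $O=O_{\alpha,\beta}$ for each relation $\alpha J=\beta$. A {\it joint} is a word $M$, $Px^nB_{p,r}$ or $B'_{p,r}x'^{\,n}P'$, with $n\ge0$. The cells, which we now call {\it spacers}, consist of $L$ or a letter $O$, then any product of joints and letters $s$ (possibly empty), then $R$.

Put $\tau(y)=y$ for a light letter $y$. For a heavy letter put $\tau(y)=Ls^QR$, written in its own copy of the alphabet. The relations of $Z$ are as follows.

\medskip
{\bf Category Z1}: the form relations; the relations of $H$ without heavy letters; and $y\lambda=\rho y=0$ for all new letters $y$. Also, for each relation $yy'=0$ of $H$ with a heavy letter, the last letter of $\tau(y)$ times the first letter of $\tau(y')$ is zero.

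\medskip
{\bf Category Z2}: $M=PB_{p,0}$, \ $M=B'_{p,0}P'$, \ $B_{p,r}s=xB_{p,r+1}$, \ $sB'_{p,r}=B'_{p,r+1}x'$.

\medskip
{\bf Category Z3}: $Px^QB_{2,0}R=R$, \ $LB'_{2,0}x'^{\,Q}P'=L$.

\medskip
{\bf Category Z4}: $x^{Q+1}=x'^{\,Q+1}=P'P=0$, and for $r\ne0$,
$$PB_{p,r}=B_{p,r}P=B'_{p,r}P'=P'B'_{p,r}=0.$$

{\bf Category Z5}: $\alpha L=OM$, \ $OR=\beta$, \ $Os=0$, where $O=O_{\alpha,\beta}$.

\begin{lemma}[On spacers]\label{spacers}
{\rm 1.} The map $\tau$ induces an embedding $H\to Z$.

{\rm 2.} Let $n\ge1$. Consider the nonzero words of $Z$ with at most $n$ letters, not counting $\lambda$, $\rho$ and the copies of $x,x'$. Each of them equals one of $Q^{O(1)}n$ exceptional words, or a word $l\,\tau(w)\,l'$. Here $w$ is a word of $H$, possibly empty, with at most $n/Q$ heavy letters, and $l,l'$ belong to a fixed set of $k^{O(1)}Q$ words, possibly empty, that contain neither $\lambda$ nor $\rho$.
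\end{lemma}

\begin{proof}
We treat the spacers for $J$; the others are symmetric. Categories Z2 and Z3 give
\begin{equation}\label{straight}
Ms^n=Px^nB_{p,n},\qquad s^nM=B'_{p,n}x'^{\,n}P',\qquad R=Ms^QR,\qquad L=Ls^QM.
\end{equation}
If $0<n<Q$, then some prime $p\le k^3$ does not divide $n$. Hence Category Z4 gives
\begin{equation}\label{length}
Ms^{Q+1}=s^{Q+1}M=0,\qquad Ms^nP=P's^nM=Ms^nM=0\quad\text{for }n\ne Q.
\end{equation}
The case $n=0$ follows from $P'P=0$. By \eqref{straight}, these equalities remain true if an $M$ to the left of the run is replaced by $L$, or an $M$ to the right of it by $R$.

Call a joint {\it consistent} if it is $M$ or if $r\equiv n\pmod p$. An inconsistent joint is zero, since $Px^nB_{p,r}=PB_{p,r-n}s^n$, and similarly for primed letters. To {\it straighten} a word is to replace its consistent joints by $Ms^n$ or $s^nM$ according to \eqref{straight}. A spacer is {\it valid} if its joints are consistent and straightening gives
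$$Ls^Q(Ms^Q)^tR\qquad\text{or}\qquad O_{\alpha,\beta}(Ms^Q)^tR,\qquad t\ge0.$$
Its value in $H$ is $J$ in the first case and $\beta=\alpha J$ in the second. Invalid spacers have value $0$. By \eqref{straight}, \eqref{length} and Category Z5, a valid spacer equals $\tau(J)$ or $\beta$ in $Z$, and an invalid one is zero.

\smallskip
1. We have $\alpha\tau(J)=OMs^QR=OR=\beta$. Together with Category Z1, this shows that $\tau$ is a homomorphism. It remains to check Lemma~\ref{values} for closed words. All relations $u=v$ take closed words to closed words.

Category Z2 changes neither the consistency of a joint nor the straightened word. Category Z3 inserts or deletes $Ms^Q$ before $R$, or $s^QM$ after $L$, in the straightened word. This preserves validity and value. The relation $\alpha L=OM$ exchanges $\alpha$ times a spacer beginning with $L$ for a spacer beginning with $O$. These spacers are valid simultaneously, and then the two values are $\alpha J$ and $\beta$. The word $OR$ is a whole spacer of value $\beta$.

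A spacer that contains $Os$ or a word of Category Z4 is invalid. Indeed, $x^{Q+1}$ gives a run that is too long, $P'P$ gives an empty run between two joints, and $PB_{p,r}$ is an inconsistent joint. If $Px^nB_{p,r}$ is followed directly by $P$, then the straightened run between these joints has length $n$. Validity then forces $n=Q$ and $r=0$. The primed words are symmetric.

For Category Z1, note that the value of a valid spacer beginning with $L$ (ending with $R$) can be written in $H$ as a word beginning (ending) with the corresponding heavy letter. This value is also a letter different from $\lambda$ and $\rho$. So the zero relations of Category Z1 apply only to closed words of value $0$. The other relations of this category hold in $H$. Hence $\tau$ is injective.

\smallskip
2. Consider a valid spacer from $L$ to $R$ with $t$ joints. After straightening it has $t+1$ runs, and each joint has supplied letters to at most one of them. So at least one run $s^Q$ was present before straightening. Therefore the closed part of our word equals $\tau(w)$, where $w$ has at most $n/Q$ heavy letters.

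Next take a nonempty proper suffix of a spacer. Straighten its complete joints. If it begins with $x^iB_{p,r}$, replace this by $B_{p,r-i}s^i$. By \eqref{straight} and \eqref{length}, the suffix is zero or equals one of
$$s^iR,\qquad B_{p,r}s^iR,\qquad x'^{\,i}P's^QR\qquad(0\le i\le Q).$$
Proper prefixes beginning with $L$ are symmetric. A nonzero prefix that begins with $O$ and contains a complete joint equals $\alpha$ times a prefix beginning with $L$. The other nonzero prefixes are $O$, $OPx^i$ and $OB'_{p,r}x'^{\,i}$ with $i\le Q$. Altogether there are $k^{O(1)}Q$ ends.

Finally, straighten a nonzero inner piece. It consists of at most two incomplete joints and a middle part. The middle part is $s^i$ with $i\le n$, or $s^i(Ms^Q)^tMs^j$ with $i,j\le Q$ and $t\le n$. This gives the $Q^{O(1)}n$ exceptional words.
\end{proof}

\subsection{Counting the canonical forms}

Some relations of $Z$ contain long powers. We shorten them by adding redundant generators. For $1\le j\le k^3$ put $n_j=j$ if $j$ is prime and $n_j=1$ otherwise. For $k^3<j\le k^3+k^2$ put $n_j=2$. Let $y$ be $\lambda$, $\rho$, or a copy of $x$ or $x'$. Add {\it abbreviations} $y_{j,i}$, $1\le i\le n_j$, with the relations
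$$y_{1,1}=y,\qquad y_{j,i+1}=y_{j,i}\,y_{j,1},\qquad y_{j+1,1}=y_{j,n_j}.$$
Then $y_{j,i}=y^{in_1\cdots n_{j-1}}$. In particular $y^Q$ and $y^D$ are now single letters, and we write them so in the relations. By the mixed radix expansion, each $y^i$ with $i\le D$ equals a word of length at most $2k^3$. We denote the semigroup $Z$ with this presentation by $Z_k(\fM)$.

\medskip
{\bf Size of the presentation.} Each letter of $Z_k(\fM)$ is specified by a bounded number of states and symbols of $\fM$ and of integers not exceeding $2k^3$. So the letters have natural binary names of length $O(\log k)$. Each side of a relation has at most four letters. Given a description of $\fM$ and the number $k$ in binary, one can recognize the names and the defining relations in time polynomial in the length of the input. This takes only the table of $\fM$, arithmetic on the indices, and primality tests.

\begin{lemma}[On stretching]\label{stretch}
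For each tape printer $\fM$ there is a constant $C$ with the following property. If $k$ is large enough and $\fM$ serves $S'$ at level $k$, then for $Z=Z_k(\fM)$ and all real $n\ge1$,
\begin{align*}
D^2\gamma_{S'}(n)&\le\gamma_Z\bigl((1+k^{-2})Qn\bigr),\\
\gamma_Z(n)&\le(1+k^{-2})D^2\gamma_{S'}(n/Q)+Q^Cn.
\end{align*}
\end{lemma}

\begin{proof}
By Lemmas \ref{codes}--\ref{spacers}, the elements $\lambda^i\tau(\sigma(t))\rho^j$ with $1\le i,j\le D$ and $t\ne0$ are nonzero and pairwise distinct. If $t$ has length at most $n$, they have length at most $n(Q+m+3)+4k^3$. This gives the first inequality.

Take a nonzero word of length at most $n$ and expand its abbreviations. Apply Lemma~\ref{spacers} to it. Decompose the resulting word of $H$ as in Section~\ref{cells}, and apply Lemmas~\ref{tape} and~\ref{codes} to its closed part. Apart from $Q^{O(1)}n$ exceptional elements, we reach the canonical form
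$$l_3\,\tau\bigl(l_2\,l_1\,\sigma(w)\,l_1'\,l_2'\bigr)\,l_3'.$$
Here $w$ is a nonempty word of $S'$. It is nonzero in $S'$ and has length at most $n/Q$, because each of its letters accounts for one $J$. The words $l_1,l_1'$ come from Lemma~\ref{codes}, the words $l_2,l_2'$ are parts of tape cells, and $l_3,l_3'$ come from Lemma~\ref{spacers}.

If $l_1=\lambda^i$ with $i\ge1$, then $l_2$ and $l_3$ are empty, since $y\lambda=0$ for $y\ne\lambda$. This gives $D$ left ends. The number of other left ends is at most
$$k^{O(1)}Q\cdot2^{O(k)}\cdot2^{m+2}\le D/(3k^2)$$
for large $k$. The same count applies on the right, and $(1+1/(3k^2))^2\le1+k^{-2}$.
\end{proof}

\section{The hierarchy of semigroups}\label{hierarchy}

For $k\ge2$ put
$$W_k=Q_2Q_3\cdots Q_{k-1},\qquad \Delta_k=D_2D_3\cdots D_{k-1},$$
so that $W_2=\Delta_2=1$. The number $\log W_k$ has order $k^4$, while $\log Q_k$ and $\log(\Delta_k/W_k)$ are $O(k^3)$. Hence
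\begin{equation}\label{small}
Q_k=W_k^{o(1)},\qquad \Delta_k=W_k^{1+o(1)}.
\end{equation}

\begin{definition}
A sequence of finite presentations $\Phi_k$, $k\ge2$, is {\it uniform} if the lengths of its relations are bounded, its letters have binary names of length $O(\log k)$, and the names and relations of $\Phi_k$ can be recognized in polynomial time, with $k$ given in binary.
\end{definition}

The next lemma places a whole uniform sequence inside one finitely presented semigroup.

\begin{lemma}[On the hierarchy]\label{tower}
For every uniform sequence $\Phi_k$ there are a finitely presented semigroup $S$ and constants $k_0,C$ such that
\begin{align*}
\Delta_k^2\,\gamma_{\Phi_k}(n)&\le C\gamma_S(CW_kn)\qquad(k\ge k_0,\ n\ge1),\\
\gamma_S(n)&\le n^{2+o(1)}+C\sum_{k:\ W_k\le Cn}\Delta_k^2\,\gamma_{\Phi_k}(Cn/W_k)\qquad(n\to\infty).
\end{align*}
\end{lemma}

\begin{proof}
For a tape printer $\fM$, let $S_k(\fM)$ be given by the disjoint union of the presentations $Z_k(\fM)$ and $\Phi_k$, with every product of letters from different parts set to zero. Its growth function is the sum of the growth functions of the two parts. This presentation is defined directly from $\fM$ and $k$. There is a polynomial-time algorithm which, given $\fM$, $k$ and a pair of words, decides whether the pair belongs to $\cR_k(S_{k+1}(\fM))$.

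By Kleene's recursion theorem there is a tape printer $\fM$ that works as follows. It reads a pair of words, coded in bits, from the work track; the first symbol that is not a bit ends the input. It clears each square beyond the input before using it. It writes down its own description and runs the above algorithm. If the answer is positive, it prints the pair and halts. Otherwise it runs forever. In the usual proof of the recursion theorem \cite[Section 6.1]{Si}, obtaining the description is a fixed computation. So a halting run takes time polynomial in $\log k$ and the length of the pair.

Fix this $\fM$ and write $S_k=S_k(\fM)$. The names of the letters of $S_{k+1}$ have length $O(\log k)$, which is at most $\lceil\log k\rceil^2$ for large $k$. The pairs in $\cR_k(S_{k+1})$ have length $O(\log^2k)$, so each is printed in $(\log k)^{O(1)}$ steps. Hence there is $k_0$ such that, for every $k\ge k_0$, the printer $\fM$ serves $S_{k+1}$ at level $k$ and Lemma~\ref{stretch} applies. Put $S=S_{k_0}$.

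We have $\gamma_{\Phi_k}\le\gamma_{S_k}$. Apply the first inequality of Lemma~\ref{stretch} at the levels $k-1,\dots,k_0$. Since $\prod(1+k^{-2})$ converges, this proves the first assertion.

For $n\ge1$ the second inequality of Lemma~\ref{stretch} gives
$$\gamma_{S_k}(n)\le(1+k^{-2})D_k^2\,\gamma_{S_{k+1}}(n/Q_k)+Q_k^Cn+\gamma_{\Phi_k}(n).$$
Iterate it until the argument is less than $1$, where the growth function vanishes. The last terms give the sum in the second assertion. The middle terms contribute at most a constant times
$$\sum_{k:\ W_k\le W_{k_0}n}\Delta_k^2\,Q_k^C\,n/W_k,$$
which is at most $n^{2+o(1)}$ by \eqref{small}.
\end{proof}

It remains to choose the sequence $\Phi_k$.

\begin{lemma}[On prescribed growth]\label{realize}
Let $h\colon\mathbb N\to[1,\infty)$ be computable from above. Suppose that $h(n)/n^\varepsilon$ is nondecreasing for some $\varepsilon>0$, and that for some constant $C_1$
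\begin{equation}\label{concave}
\log h(N)\le C_1\frac Nn\log h(n)\qquad\text{whenever }2\le n\le N.
\end{equation}
Then there is a finitely presented semigroup $S$ with $\gamma_S(n)\sim n^2h(n)$.
\end{lemma}

\begin{proof}
Note that $h(n)\ge n^\varepsilon$. A {\it scale of level $k$} is a number $\omega=W_kw$, where $w$ is a power of two and $1\le w<Q_k$. A scale determines $k$ and $w$. Each interval $[x,2x]$ with $x\ge1$ contains at least one scale and at most four. Put
$$\mu(\omega)=(kw\Delta_k/W_k)^2.$$
This is a computable positive integer, and $\mu(\omega)=\omega^{o(1)}$ by \eqref{small}. Fix an integer $C_0$ such that $\mu(\omega)\le C_0\,\omega^{\varepsilon/2}$ for all scales. Call an integer $j\ge1$ {\it admissible for $\omega$} if
$$\mu(\omega)\,2^i\le C_0\,h(i\omega)\qquad\text{for all }i\text{ with }2\le i\le j.$$
The inadmissible pairs $(\omega,j)$ form a recursively enumerable set, because $h$ is computable from above.

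Let $T_k$ be the monoid with zero on the letters $t,u_0,u_1$ in which a word is set to zero unless it is a subword of some word
$$t^{w-1}u_{i_1}t^{w-1}u_{i_2}\cdots t^{w-1}u_{i_j}t^{w-1},$$
where $W_kw$ is a scale of level $k$ and $j$ is admissible for it. There are at most $3Q_k^2$ nonzero words with at most one letter $u_i$, and they do not depend on $h$. A nonzero word with $j\ge2$ such letters determines $w$. For each $w$ and each admissible $j\ge2$ there are exactly $w^22^j$ of these words, and their lengths lie between $jw/2$ and $2jw$.

The zero words of $T_k$ can be enumerated uniformly in $k$. So one counter machine prints the relations of $T_k$ whenever its second counter holds $k$. Precede it by a loop that clears this counter and by $k$ instructions that increase it. We obtain counter printers with $k+O(1)$ states and a fixed number of counters. Let $\Phi_k$ be the corresponding presentations from Section~\ref{embedding}. They differ only in the length of this initial chain of states and in the number of flags, so they form a uniform sequence. By Lemma~\ref{counter},
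$$k^2n^2\gamma_{T_k}(n)\le\gamma_{\Phi_k}(7n),\qquad\gamma_{\Phi_k}(n)\le Ck^2n^2\gamma_{T_k}(Cn),$$
with $C$ independent of $k$.

Let $S$ be the semigroup given by Lemma~\ref{tower}. Put
$$\Sigma(N)=\sum\mu(\omega)\,2^j,$$
where the sum is over all scales $\omega$ and admissible $j\ge2$ with $j\omega\le N$. Substitute the bounds on $\gamma_{\Phi_k}$ into Lemma~\ref{tower}. By \eqref{small}, the terms $3Q_k^2$ contribute at most $n^{2+o(1)}$. So
\begin{equation}\label{upper}
\gamma_S(n)\le n^{2+o(1)}+Cn^2\,\Sigma(Cn).
\end{equation}
Taking $n=\lceil2N/W_k\rceil$ in the lower bounds, we get
\begin{equation}\label{lower}
N^2\mu(\omega)\,2^j\le C\gamma_S(CN)
\end{equation}
for every term of $\Sigma(N)$ whose level $k$ is at least $k_0$.

\smallskip
We first show that $\Sigma(N)=O(h(N))$. Let $N\ge2$ and put $\Lambda=\log(C_0h(N))$. Every term satisfies
$$\mu(\omega)2^j\le C_0h(j\omega)\le C_0(j\omega/N)^\varepsilon h(N).$$
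In particular $j\le\Lambda$. For a fixed scale, the sum over $j$ is at most twice its largest term. So the scales $\omega\le2N/\Lambda$ contribute at most $2C_0h(N)\sum_\omega(\Lambda\omega/N)^\varepsilon$. This is $O(h(N))$, since each interval $[x,2x]$ contains at most four scales. There are $O(\log N)$ other scales $\omega\le N$, and for them $j\le\Lambda/2$. They contribute at most $N^{o(1)}\sqrt{h(N)}=O(h(N))$. Now \eqref{upper} gives $\gamma_S(n)\le Cn^2h(Cn)$.

\smallskip
For the opposite bound let $N$ be large, and now put $\Lambda=\log h(N)$. By \eqref{concave} with $n=2$, the ratio $N/\Lambda$ is bounded away from zero. Let $\omega$ be the least scale with
$$\omega\ge\max(W_{k_0},\,2C_1N/\Lambda).$$
Then $\omega=O(N/\Lambda)$ and $\mu(\omega)=O(N^{\varepsilon/2})$. Let $j$ be the largest integer with $\mu(\omega)2^j\le h(N)$. We have $2\le j\le\Lambda$, so $j\omega=O(N)$.

This $j$ is admissible. Indeed, let $2\le i\le j$. If $i\omega\ge N$, then $\mu(\omega)2^i\le h(N)\le h(i\omega)$. If $i\omega<N$, then \eqref{concave} gives
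$$\log h(i\omega)\ge\frac{\Lambda\,i\omega}{C_1N}\ge2i.$$
Thus $2^i\le\sqrt{h(i\omega)}$, while $\mu(\omega)\le C_0\omega^{\varepsilon/2}\le C_0\sqrt{h(i\omega)}$.

Apply \eqref{lower} with $\max(N,j\omega)$ in place of $N$. Since $\mu(\omega)2^j>h(N)/2$, we obtain $N^2h(N)\le C\gamma_S(CN)$.
\end{proof}

Both remaining theorems of the introduction follow from this lemma.

\begin{proof}[Proof of Theorem A]
Condition 1) clearly implies 3). It implies 2) by passing to the semigroup algebra.

Let $\gamma$ be a growth function as in 2) or 3). Then $\gamma+1$ is nondecreasing and submultiplicative. For a recursively presented semigroup we can enumerate all true equalities of words, which computes $\gamma$ from above. For a finitely presented algebra, the coefficients of the relations lie in a finitely generated subfield of $F$. This subfield is computable, and extension of scalars does not change dimensions. Enumerating the products of the relations by words, and using linear algebra, we again compute $\gamma$ from above. So each of 2) and 3) implies 4).

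Assume 4). We may take $\varepsilon$ to be rational. Put
$$h(n)=\max_{1\le i\le n}\Bigl(\frac ni\Bigr)^\varepsilon\,\frac{g(i)}{i^2}.$$
Then $h$ is computable from above, $h(n)/n^\varepsilon$ is nondecreasing, and $h(n)\ge n^\varepsilon$. Let $C$ be the constant in $f\sim g$. By the assumption on $f$,
$$g(n)\le n^2h(n)\le C\max_{i\le n}\Bigl(\frac ni\Bigr)^{2+\varepsilon}f(Ci)\le Cf(Cn)\le C^2g(C^2n).$$
So $n^2h(n)\sim f(n)$. For $2\le n\le N$, submultiplicativity gives
$$h(N)\le C^2g(C^2N)\le C^2g(n)^{2C^2N/n}\le C^2h(n)^{(1+2/\varepsilon)\,2C^2N/n}.$$
Since $\log h(n)\ge\varepsilon$, this implies \eqref{concave}. Lemma~\ref{realize} now gives 1).
\end{proof}

{\bf Remark.} Suppose that $f$ is computable and that, for $n\ge n_0$, the ratio $f(n)/n^{2+\varepsilon}$ increases while $\log f(n)/n$ decreases. Then Theorem~A applies to $f(n_0n)$, which is submultiplicative. This covers all the examples in the introduction.

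\begin{proof}[Proof of Theorem B]
We have seen that the growth function $\gamma$ of a finitely presented semigroup or algebra is computable from above. Since it takes integer values, it is computable with the halting oracle. So are rational approximations to $\log\gamma(n)/\log n$ within $1/n$. Together with Bergman's theorem, this shows that no other values occur.

Finite, free commutative and free semigroups give the values $0,1,2,\infty$. Let $2<\alpha<\infty$ and $\alpha=\limsup b_i$, where the sequence $b_i$ is computable with the halting oracle. Fix an integer $A>\alpha$; we may assume that $0\le b_i\le A$. By the limit lemma there is a computable array of rationals $b_{i,s}\in[0,A]$ such that $b_{i,s}=b_i$ for all large $s$.

To a pair $(i,t)$ assign the number $b_{i,t}$ if $t$ is the least index from which $b_{i,s}$ is constant in $s$, and the number $0$ otherwise. The second case is recursively enumerable. Listing the pairs computably, we get a sequence $a_0,a_1,\dots$ in $[0,A]$ that is computable from above. It consists of the terms $b_i$, each taken once, and of zeros. So $\limsup a_i=\alpha$.

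Choose a rational $\varepsilon$ with $0<\varepsilon<\alpha-2$, and put
$$h(n)=n^\varepsilon\max_{0\le i\le\log n}2^{i(a_i-2-\varepsilon)}.$$
Then $n^\varepsilon\le h(n)\le n^A$, which implies \eqref{concave}. The other assumptions of Lemma~\ref{realize} are clear. We have $h(2^i)\ge2^{i(a_i-2)}$, and $h(n)=O(n^{\alpha-2+\delta})$ for every $\delta>0$. Hence the semigroup given by that lemma has dimension $\alpha$, and so does its semigroup algebra.
\end{proof}

\begin{corollary}\label{lie}
A function $f$ that satisfies the assumption and the conditions of Theorem~A is equivalent to the growth function of a finitely presented Lie algebra over $F$.
\end{corollary}

\begin{proof}
Let $\cA$ be a finitely presented unital algebra with growth equivalent to $f$. Zelmanov and Zhang \cite{ZZ} proved that for $n\ge3$ the universal central extension of $\mathfrak{sl}_n(\cA)$ is finitely presented whenever $\cA$ is. Let $\mathcal L$ be this extension for $n=5$.

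Let $V$ be the span of $1$ and the generators of $\cA$. The Lie algebra $\mathfrak{sl}_5(\cA)$ is generated by the spaces $VE_{ij}$, $i\ne j$. Commutators of length at most $n$ lie in $M_5(V^n)$, and the span of those of length $O(n)$ contains $V^nE_{12}$. So the growth of $\mathfrak{sl}_5(\cA)$ is equivalent to $f$. Choose $r$ generators of $\mathcal L$ and use their images as generators of $\mathfrak{sl}_5(\cA)$. A left-normed commutator $[z,y]$ in $\mathcal L$, with $y$ a generator, depends only on $y$ and the image of $z$. Hence $\gamma_{\mathcal L}(n+1)\le r+r\gamma_{\mathfrak{sl}_5(\cA)}(n)$. Also $\gamma_{\mathcal L}\ge\gamma_{\mathfrak{sl}_5(\cA)}$, so $\gamma_{\mathcal L}\sim f$.
\end{proof}

\section{Further questions and considerations}

We have not removed the assumption on $f$ in Theorem~A. It excludes functions very close to $n^2$, such as $n^2\log n$, and functions that stay almost constant over long intervals, which occur in \cite{BZ}. The first are out of reach because of the term $n^{2+o(1)}$ in Lemma~\ref{tower}. The second are out of reach because the ends of counter cells multiply every count by $n^2$. For such functions Theorem~C gives an answer only up to a quadratic factor.

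\medskip
{\bf Question 1.} {\it Is the growth function of every finitely generated recursively presented semigroup equivalent to that of a finitely presented semigroup, or at least of a finitely presented algebra?}

\medskip
{\bf Question 2.} {\it Can the loss of $2$ in the Gelfand--Kirillov dimension in Theorem~C be reduced?}
\medskip

Our semigroups contain nonzero idempotents, and their relations do not preserve length. In these respects they differ from the semigroup of \cite{IK}.

\medskip
{\bf Question 3.} {\it Which of the growth functions in Theorem~A occur for finitely presented nilsemigroups?}
\medskip

Finally, the construction relies on the zero to discard incorrect words. It says nothing about the existence of finitely presented groups of intermediate growth.

\begin{thebibliography}{99}

\bibitem{AKS} M.~Agrawal, N.~Kayal, N.~Saxena, {\it PRIMES is in P}, Ann. of Math. 160 (2004), 781--793.

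\bibitem{AAJZ} A.~Alahmadi, H.~Alsulami, S.~K.~Jain, E.~Zelmanov, {\it Algebras and semigroups of locally subexponential growth}, arXiv:1703.08733.

\bibitem{BSS} J.~P.~Bell, L.~W.~Small, A.~Smoktunowicz, {\it Primitive algebraic algebras of polynomially bounded growth}, arXiv:1011.4133.

\bibitem{BZ} J.~Bell, E.~Zelmanov, {\it On the growth of algebras, semigroups, and hereditary languages}, Invent. Math. 224 (2021), 683--697.

\bibitem{BI} A.~Ya.~Belov, I.~A.~Ivanov, {\it Construction of semigroups with some exotic properties}, Comm. Algebra 31 (2003), 673--696.

\bibitem{Be} V.~Ya.~Belyaev, {\it Subrings of finitely presented associative rings}, Algebra i Logika 17 (1978), 627--638.

\bibitem{DRS} B.~Durand, A.~Romashchenko, A.~Shen, {\it Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012), 731--764.

\bibitem{Ga} P.~G\'acs, {\it Reliable cellular automata with self-organization}, J. Stat. Phys. 103 (2001), 45--267.

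\bibitem{GLMZ} B.~Greenfeld, P.-H.~Leemann, C.~G.~Moreira, E.~Zelmanov, {\it Polynomial complexity, random graphs, and strict ergodicity}, arXiv:2611.08973.

\bibitem{Hi} G.~Higman, {\it Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961), 455--475.

\bibitem{IK} I.~A.~Ivanov-Pogodaev, A.~Ya.~Kanel-Belov, {\it Semigroup of paths on a family of complexes with uniform ellipticity} (in Russian), arXiv:2206.11031.

\bibitem{KS} O.~G.~Kharlampovich, M.~V.~Sapir, {\it Algorithmic problems in varieties}, Internat. J. Algebra Comput. 5 (1995), 379--602.

\bibitem{Ko} D.~Ko\c cak, {\it On growth of metabelian Lie algebras}, arXiv:1609.06901.

\bibitem{KL} G.~R.~Krause, T.~H.~Lenagan, {\it Growth of Algebras and Gelfand--Kirillov Dimension}, revised edition, Amer. Math. Soc., 2000.

\bibitem{Mi} M.~L.~Minsky, {\it Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.

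\bibitem{Mu} V.~L.~Murskii, {\it Isomorphic embeddability of a semigroup with an enumerable set of defining relations in a finitely presented semigroup}, Mat. Zametki 1 (1967), 217--224.

\bibitem{Si} M.~Sipser, {\it Introduction to the Theory of Computation}, 3rd edition, Cengage Learning, 2013.

\bibitem{SB} A.~Smoktunowicz, L.~Bartholdi, {\it Images of Golod--Shafarevich algebras with small growth}, arXiv:1108.4267.

\bibitem{ZZ} E.~Zelmanov, Z.~Zhang, {\it Finite presentability of universal central extensions of $\mathfrak{sl}_n$}, arXiv:2004.05292.

\end{thebibliography}

\end{document}
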